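\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand\R{\mathbb{R}}
\newcommand\e{\varepsilon}
\newcommand\la{\lambda}
\newcommand\dv{\operatorname{div}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\sa{\mathsf{a}}
\newcommand\sfb{\mathsf{b}}
\newcommand\tW{\widetilde W}
\newcommand\jb[1]{\langle #1\rangle}
\newcommand\tn[1]{|\!|\!|#1|\!|\!|}

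\begin{document}
\title{Global existence of 3D gravity-capillary water waves in finite depth with strong surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study three-dimensional irrotational water waves above a flat bottom, under the action of both gravity and surface tension. For every Bond number larger than $1/3$, we prove that small, smooth and localized initial data generate global solutions, which decay and scatter to linear waves. The proof combines dispersive estimates, a quadratic correction of the scaling vector field, and an energy method based on the Hamiltonian structure.
\end{abstract}

\section{Introduction}

This paper deals with an incompressible, inviscid and irrotational fluid lying between a flat bottom and a free surface. We choose units in which the density, the gravity and the depth at rest equal one, so that the fluid fills $\{(x,Y)\in\R^2\times\R:\ 0<Y<1+h(t,x)\}$. In the formulation of Zakharov \cite{Z} and Craig and Sulem \cite{CS}, the motion is governed by
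\begin{equation}\label{WW}
\left\{\begin{aligned}
\partial_th&=G(h)\psi,\\
\partial_t\psi&=-h+\sigma\dv\frac{\nabla h}{\sqrt{1+|\nabla h|^2}}-\frac12|\nabla\psi|^2+\frac{(G(h)\psi+\nabla h\cdot\nabla\psi)^2}{2(1+|\nabla h|^2)}.
\end{aligned}\right.
\end{equation}
Here $\psi$ is the trace on the surface of the velocity potential $\phi$, which is harmonic in the fluid and satisfies $\partial_Y\phi=0$ on the bottom. The Dirichlet-Neumann operator is $G(h)\psi=(\partial_Y\phi-\nabla h\cdot\nabla_x\phi)|_{Y=1+h}$. The surface tension coefficient $\sigma$ is, in these units, the Bond number. We impose
\begin{equation}\label{data}
(h,\psi)|_{t=0}=(h_0,\psi_0),\qquad x\in\R^2,
\end{equation}
and ask whether a small localized disturbance of the rest state stays smooth for all time.

The local theory of \eqref{WW} is well developed; see Alazard, Burq and Zuily \cite{ABZ}, de Poyferr\'e and Nguyen \cite{PN} and the book of Lannes \cite{L}. In infinite depth, global small solutions in three dimensions were constructed by Germain, Masmoudi and Shatah \cite{GMS1} and Wu \cite{Wu} for gravity waves, and in \cite{GMS2} for capillary waves. Deng, Ionescu, Pausader and Pusateri \cite{DIPP} then treated the two forces together. Above a flat bottom, Wang proved global existence without surface tension \cite{W1} and without gravity \cite{W2}.

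To our knowledge, global existence in finite depth with both forces present has remained open for every $\sigma>0$. The dispersion relation is
\[
\Lambda(r)=\sqrt{(1+\sigma r^2)\,r\tanh r}=r+\tfrac12\big(\sigma-\tfrac13\big)r^3+O(r^5),\qquad r=|\xi|.
\]
Linear waves decay at best like $t^{-1}$, which is not integrable, and long waves moving in the same direction are almost resonant. When $\sigma>1/3$, the case of strong surface tension, long waves are modelled by the KP-I equation. The full system then has localized solitary waves of arbitrarily small energy, found by Groves and Sun \cite{GS} and by Buffoni, Groves, Sun and Wahl\'en \cite{BGSW}. We solve the global problem in this whole regime.

\subsection{Main results and strategy}

Let $\sa=\sqrt{1+\sigma|D|^2}$ and $\sfb=\sqrt{|D|\tanh|D|}$, so that $\Lambda=\Lambda(|D|)=\sa\sfb$, and put
\[
z=\sa h+i\sfb\psi .
\]

\begin{thm}\label{main}
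Let $\sigma>1/3$, $\gamma>0$ and $M=10^6$. There is $\bar\e=\bar\e(\sigma,\gamma)>0$ with the following property. If $h_0,\psi_0$ are real Schwartz functions and
\[
\e_0:=\|\jb{x}^{20M}(h_0,\nabla\psi_0)\|_{H^{20M}}\le\bar\e,
\]
then \eqref{WW}-\eqref{data} has a unique global solution $(h,\psi)\in C^\infty([0,\infty);\cS(\R^2))$. It satisfies
\begin{align*}
\|(h,\nabla\psi)(t)\|_{W^{M,\infty}}&\lesssim\e_0(1+t)^{-1+\gamma},\\
\|(h,\nabla\psi)(t)\|_{W^{M,p}}&\lesssim\e_0(1+t)^{-1+2/p},\qquad 2\le p\le6 .
\end{align*}
Moreover, there is $z_+\in H^M$ such that
\[
\|z(t)-e^{-it\Lambda}z_+\|_{H^M}\lesssim\e_0^2(1+t)^{-1/5}.
\]
\end{thm}

\begin{rem}
No symmetry is assumed, and $\int h_0\,dx$ need not vanish. By time reversal the same result holds for $t\le0$. The solitary waves mentioned above show that small energy alone does not imply scattering. We have not tried to optimize $M$ or the exponent $1/5$. The range $0<\sigma\le1/3$ is not covered, since the lower bound on $\Lambda''$ in Lemma \ref{convex} fails there.
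\end{rem}

Let us describe the proof. Its treatment of low frequencies resembles an idea used by Song \cite{Song} in the final data problem for the 3D Euler-Korteweg system with zero sound speed, which has antecedents in \cite{HN,GNT2}. The interaction of a wave with its conjugate is resonant at zero frequency. Its worst part, however, goes into the velocity potential, and the nonlinearity sees the potential only through its derivatives. One should therefore estimate just the density and the gradient of the potential, after removing a quadratic second approximation. System \eqref{WW} has the same structure, with $h$ in place of the density. The term $|\nabla\psi|^2$ has nonzero mean, but it only drives $\psi$. In terms of $z$, the whole nonlinearity carries a factor of the output frequency.

For the Cauchy problem we must also propagate the localization of the profile $f=e^{it\Lambda}z$. As in \cite{GMS2,W2}, we measure it by the scaling and rotation fields, and as in \cite{DIPP} we use many rotations. In the space-time resonance method \cite{GMS1}, the scaling field produces a factor $t\Sigma\Phi$, where
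\[
\Phi=\Lambda(|\xi_1+\xi_2|)\pm\Lambda(|\xi_1|)\pm\Lambda(|\xi_2|),\qquad\Sigma=\xi_1\cdot\nabla_{\xi_1}+\xi_2\cdot\nabla_{\xi_2}.
\]
For $\sigma>1/3$ the function $\Lambda$ is strictly convex, so $\Phi$ does not vanish at nonzero collinear frequencies. We turn this into two identities,
\[
1=A\Phi+B\,\xi_1\wedge\xi_2,\qquad \Sigma\Phi=A'\Phi+B'\,\xi_1\wedge\xi_2,
\]
with precise bounds in the long wave limit. Multiples of $\Phi$ are removed by a normal form \cite{Sh}, and multiples of $\xi_1\wedge\xi_2$ are null forms. Splittings of this kind go back to Kosecki's work \cite{K} on Klein-Gordon equations. The first identity shows that $f$ converges at a polynomial rate. The second defines the second approximation of the weighted unknown, and it loses nothing at low frequency because $A'$ is bounded.

The loss of derivatives is handled by an energy method. Following Rousset and Tzvetkov \cite{RT} (see also \cite[Chapter 9]{L}), we count $\partial_t$ among the vector fields. Every error term is then a derivative of the Hamiltonian, and one multilinear estimate controls all of them.

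Section 2 collects the basic tools and states the bootstrap lemma. Section 3 contains the dispersive estimates and the second approximation. The bootstrap lemma is proved in Section 4, and Theorem \ref{main} in Section 5.

\section{Preliminaries}

We fix
\[
n_0=8M,\qquad N=10M,\qquad\eta=10^{-3},\qquad\delta=\min(\gamma/2,10^{-11}).
\]
Implicit constants may depend on $\sigma$, $\delta$ and the number of derivatives. We write $\jb{x}=(1+|x|^2)^{1/2}$ and $x\wedge x'=x_1x_2'-x_2x_1'$. The fields $\Omega=x\wedge\nabla$ and $S=x\cdot\nabla$ act componentwise, and
\[
\|w\|_{n,p}=\sum_{|\alpha|+k\le n}\|\partial_x^\alpha\Omega^kw\|_{L^p(\R^2)}.
\]
Since $\Omega$ commutes with $|D|$, we have $\|w\|_{n,2}\sim\|(1+|D|+|\Omega|)^nw\|_{L^2}$. Hence the norms $\|\cdot\|_{n,2}$ can be interpolated in $n$.

The hypothesis on $\sigma$ enters through the next lemma.

\begin{lem}\label{convex}
For $r>0$, $k\ge0$ and $j=0,1,2$,
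\[
1\le\Lambda'(r)\sim\jb{r}^{1/2},\qquad\Lambda''(r)\sim r\jb{r}^{-3/2},\qquad|r^k\Lambda^{(j+k)}(r)|\lesssim\Lambda^{(j)}(r).
\]
\end{lem}

\begin{proof}
In view of the expansions of $\Lambda$ at $0$ and $\infty$, it suffices to show that $\Lambda''>0$. Put $s=2r$, $a=s/(2\sinh s)$ and $b=\sigma r^2/(1+\sigma r^2)$. Then $r\Lambda'/\Lambda=\frac12+a+b$, and
\[
r^2\Lambda''/\Lambda=a^2+a(1+2b-s\coth s)+\tfrac34-(1-b)^2 .
\]
This is strictly increasing in $\sigma$, so we only need it to be nonnegative for $\sigma=1/3$. In that case its product with $4(12+s^2)^2\sinh^2s$ is
\[
s^2(12+s^2)^2(1-2\cosh s)+6s(12+s^2)(4+s^2)\sinh s+(3s^4+72s^2-144)\sinh^2s .
\]
The Taylor series of this even function begins with $8s^6$. Let $k\ge8$ be even, and write $(k)_j=k!/(k-j)!$. Discarding the middle term, we see that the coefficient of $s^k/k!$ is at least
\[
2^{k-1}\big[\tfrac3{16}(k)_4+18(k)_2-144\big]-2\big[(k)_6+24(k)_4+144(k)_2\big].
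\]
This equals $13824$ for $k=8$ and $669312$ for $k=10$. For $k\ge12$ it is positive because $3\cdot2^{k-5}>2(k-4)(k-5)+48$ and $2^{k-1}(18(k)_2-144)>288(k)_2$.
\end{proof}

\subsection{Littlewood-Paley theory and bilinear multipliers}

For $\la\in2^{\mathbb Z}$, let $w_\la=P_\la w$ be the usual homogeneous dyadic pieces, defined by a real radial cutoff supported in $\la/2\le|\xi|\le2\la$ (see \cite{BCD}). We use Bernstein's inequalities freely, in particular $\jb{\la}\|w_\la\|_{n,p}\lesssim\|w_\la\|_{n+1,p}$. Set
\[
\tn{w}_{n,p}=\sum_\la\|w_\la\|_{n,p},\qquad[w_\la]_n=\la^{-1}\|w_\la\|_{n,2}+\|xw_\la\|_{n,2}.
\]

A \emph{block} consists of three dyadic numbers $\la,\la_1,\la_2$ and two signs $\iota_1,\iota_2$. Its region is the set where $|\xi|,|\xi_1|,|\xi_2|$ are within a factor $4$ of $\la,\la_1,\la_2$, with $\xi=\xi_1+\xi_2$. We keep only the blocks with nonempty region, and write
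\[
\mu=\min(\la,\la_1,\la_2),\qquad\nu=\max(\la,\la_1,\la_2),
\]
\[
\Phi=\Lambda(|\xi|)-\iota_1\Lambda(|\xi_1|)-\iota_2\Lambda(|\xi_2|),\qquad\omega=\xi_1\wedge\xi_2 .
\]
There are $O(1)$ blocks with given $\mu,\nu$. Relabel $-\xi,\xi_1,\xi_2$ as $\zeta_1,\zeta_2,\zeta_3$, where $\zeta_1$ corresponds to $\mu$. Then $\zeta_1+\zeta_2+\zeta_3=0$, $|\zeta_2|\sim|\zeta_3|\sim\nu$ and $\omega=\pm\zeta_1\wedge\zeta_2$.

\begin{defn}
A symbol $m$ on the region of a block belongs to $\cM(K)$ if, in the coordinates $(\zeta_1,\zeta_2)$,
\[
|\partial_{\zeta_1}^\alpha\partial_{\zeta_2}^\beta m|\le C_{\alpha\beta}K\mu^{-|\alpha|}\nu^{-|\beta|}\quad\text{for all }\alpha,\beta,
\]
with constants independent of the block. With $w^+=w$ and $w^-=\bar w$, we define
\[
T_m(w_1,w_2)=P_\la\,\frac1{(2\pi)^4}\iint e^{ix\cdot\xi}\,m\,\widehat{P_{\la_1}w_1^{\iota_1}}(\xi_1)\,\widehat{P_{\la_2}w_2^{\iota_2}}(\xi_2)\,d\xi_1d\xi_2 .
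\]
\end{defn}

We have $\cM(K)\cM(K')\subset\cM(KK')$ and $\omega\in\cM(\mu\nu)$, and the dyadic cutoffs lie in $\cM(1)$. The class $\cM(K)$ is preserved by $\Sigma$ and by $\Omega_1+\Omega_2$, where $\Omega_j=\xi_j\wedge\nabla_{\xi_j}$. Rescaling $\zeta_1$ and $\zeta_2$ shows that a symbol in $\cM(K)$, once cut off, has a kernel of $L^1$ norm $O(K)$. H\"older's inequality and the Leibniz rule therefore give
\begin{equation}\label{bil}
\|T_m(w_1,w_2)\|_{n,p}\lesssim K\|P_{\la_1}w_1\|_{n,p_1}\|P_{\la_2}w_2\|_{n,p_2},\qquad\frac1p=\frac1{p_1}+\frac1{p_2}\le1 .
\end{equation}
With $\cD=\partial_t+i\Lambda$, we also have the normal form identity
\begin{equation}\label{nf}
\cD T_m(w_1,w_2)=iT_{m\Phi}(w_1,w_2)+T_m(\cD w_1,w_2)+T_m(w_1,\cD w_2).
\end{equation}

\subsection{The Dirichlet-Neumann operator and the Hamiltonian}

Write $U=(h,\psi)$ and $u=(h,\nabla\psi)$. We use a fixed point formulation of the elliptic problem, as in \cite{AD,W1}. On the strip $\R^2\times[0,1]$ let $v=\nabla_{x,y}[\phi(x,y(1+h))]$. The Dirichlet integral of $\phi$ equals $\langle(I+Q)v,v\rangle$, where the bracket is the $L^2$ product on the strip and
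\[
I+Q=\begin{pmatrix}(1+h)I_2&-y\nabla h\\-y\nabla h^{T}&\dfrac{1+y^2|\nabla h|^2}{1+h}\end{pmatrix}.
\]
If a prime denotes the horizontal part of a vector, then
\begin{equation}\label{DN}
G(h)\psi=\big((I+Q)v\big)_3\big|_{y=1}=-\dv\int_0^1\big((I+Q)v\big)'dy .
\end{equation}
For $h=0$ the field $v$ reduces to
\[
v_0=\Big(\frac{\cosh y|D|}{\cosh|D|}\nabla\psi,\ -\frac{\sinh y|D|}{|D|\cosh|D|}\dv\nabla\psi\Big),\qquad\|v_0\|_{L^2}=\|\sfb\psi\|_{L^2}.
\]
Let $R$ be the orthogonal projection of $L^2$ onto the gradients of functions vanishing at $y=1$. The elliptic problem says that $R(I+Q)v=0$ and $Rv=v-v_0$. Hence
\begin{equation}\label{fix}
v=v_0-RQv,\qquad\langle(I+Q)v,v\rangle=\|v_0\|_{L^2}^2+\langle Qv,v_0\rangle .
\end{equation}
System \eqref{WW} now takes the form
\begin{equation}\label{sys}
\partial_th=\sfb^2\psi+\dv\cF,\qquad\partial_t\psi=-\sa^2h+\cG,\qquad\cF=-\int_0^1\big((I-R)Qv\big)'dy .
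\end{equation}
Here $\cG$ is an analytic function of $(h,\nabla h,\nabla^2h,v|_{y=1})$ vanishing to second order at the origin.

For functions on the strip or on $\R^2$, and $1\le p\le\infty$, set
\[
|F|_{n,p}=\sum_{|\alpha|+k\le n}\sup_{0\le y\le1}\|\partial_x^\alpha\Omega^kF(\cdot,y)\|_{B^{1/2}_{p,\infty}(\R^2)} .
\]
The characterization of Besov spaces by differences gives $|F_1F_2|_{n,p}\lesssim|F_1|_{n,p_1}|F_2|_{n,p_2}$ when $1/p=1/p_1+1/p_2$. On $\R^2$ we have $\|F\|_{n,p}\lesssim|F|_{n,p}\lesssim\|F\|_{n+1,p}$.

\begin{lem}\label{expansion}
The operators $R$ and $\nabla\psi\mapsto v_0$, and their commutators with $S$, are bounded for every norm $|\cdot|_{n,p}$. If $\|u\|_{n+3,\infty}$ is small enough, depending on $n$, then $(\cF,\cG)=\sum_{j\ge2}\cT_j(u,\dots,u)$, where the $\cT_j$ are fixed multilinear operators satisfying
\begin{equation}\label{multi}
\|\cT_j(u_1,\dots,u_j)\|_{n,p}\le C_n^j\prod_{i=1}^j\|u_i\|_{n+3,p_i},\qquad\frac1p=\sum_i\frac1{p_i}\le1 .
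\end{equation}
The same bound holds for $S\cT_j(u_1,\dots,u_j)-\sum_i\cT_j(u_1,\dots,Su_i,\dots,u_j)$.
\end{lem}

\begin{proof}
The multipliers defining $v_0$ are smooth symbols of order zero, uniformly in $y$. This gives the assertions on $v_0$. The Green function of $|\xi|^2-\partial_y^2$, with the Neumann condition at $0$ and the Dirichlet condition at $1$, is
\[
\frac{\cosh(|\xi|\min(y,y'))\,\sinh(|\xi|(1-\max(y,y')))}{|\xi|\cosh|\xi|}.
\]
It is smooth at $\xi=0$. Applying $(i\xi,\partial_y)\otimes(-i\xi,\partial_{y'})$ to it, we find
\[
RF=F_3e_3+\int_0^1k(D;y,y')F(\cdot,y')\,dy',\qquad|\partial_\xi^\alpha k|\lesssim\jb{\xi}^{1-|\alpha|}e^{-|\xi||y-y'|/2}.
\]
The $j$-th inhomogeneous dyadic piece of $k$ has a kernel with $L^1_x$ norm $O(2^je^{-c2^j|y-y'|})$, whose integral in $y'$ is $O(1)$. So $R$ is bounded for $|\cdot|_{0,p}$. Commuting with $\Omega$ or $S$ applies $\xi\wedge\nabla_\xi$ or $-\xi\cdot\nabla_\xi$ to $k$, which preserves its bounds. This proves the first statement.

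Now expand $Q$ and $\cG$ in power series and insert $v=\sum_{j\ge0}(-RQ)^jv_0$. The terms of degree $j$ are built from $h,\nabla h,\nabla^2h,v_0$ by products and at most $j$ applications of $R$, and their coefficients have total size at most $C^j$. The first statement, the product estimate and the Leibniz rule for $S$ complete the proof.
\end{proof}

System \eqref{WW} is Hamiltonian \cite{Z}. It reads $\partial_th=\delta\cH/\delta\psi$, $\partial_t\psi=-\delta\cH/\delta h$, with
\[
\cH(U)=\frac12\langle(I+Q)v,v\rangle+\int_{\R^2}\Big(\frac12h^2+\sigma\big(\sqrt{1+|\nabla h|^2}-1\big)\Big)dx .
\]
Since $S$ is not a symmetry, we introduce $\cH(s;U)=e^{-2s}\cH(U(e^{-s}\cdot))$. This amounts to replacing $\nabla_x$ by $e^{-s}\nabla_x$. In particular the kinetic energy is still given by \eqref{fix}, with a symmetric matrix $Q$ depending smoothly on $(s,h,y\nabla h)$. For $e\in\{0,1\}$, let $\cH^e_r$ be the symmetric $r$-linear form $\partial_s^ed_U^r\cH(0;U)$. Put
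\[
\|U\|_\cE=\|\sa h+i\sfb\psi\|_{L^2},\qquad\|U\|_\cC=\|(h,\nabla\psi)\|_{W^{2,\infty}} .
\]

\begin{lem}\label{ham}
Let $U,V,U_i$ be real Schwartz pairs, with $\|U\|_\cC$ small. For $r\ge2$ and $e\in\{0,1\}$,
\begin{equation}\label{Hr}
|\cH_r^e[U_1,\dots,U_r]|\lesssim\|U_1\|_\cE\|U_2\|_\cE\prod_{i\ge3}\|U_i\|_\cC .
\end{equation}
Moreover $\cH^0_2[V,V]\sim\|V\|_\cE^2$, $\cH(U)\sim\|U\|_\cE^2$ and $|\cH^1_1[V]|\lesssim\|U\|_\cE\|V\|_\cE$.
\end{lem}

\begin{proof}
The norm $\|U_i\|_\cE$ controls $\|h_i\|_{H^1}$ and $\|\sfb\psi_i\|_{L^2}$. So \eqref{Hr} is clear for the potential energy and for $\|v_0\|_{L^2}^2$. By \eqref{fix}, what remains is the series of the terms $\pm\langle QRQ\cdots RQv_0,v_0\rangle$ with $j\ge1$ factors $Q$. Differentiating such a term gives at most $(j+2)^{r+1}$ expressions
\[
\langle Q_1RQ_2\cdots RQ_jw,\tilde w\rangle,
\]
where each entry of the list $\tilde w,Q_1,\dots,Q_j,w$ is $v_0$, $Q$ or a derivative of one of them.

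We bound in $|\cdot|_{0,\infty}$ the entries containing neither $U_1$ nor $U_2$. An entry containing exactly one of them is bounded in $L^2$ by the corresponding $\cE$ norm. A matrix entry containing both is bounded in $L^1$ by $\|U_1\|_\cE\|U_2\|_\cE$. In all cases each further $U_i$ contributes a factor $\|U_i\|_\cC$.

Since $R$ is self-adjoint, we may move the operators standing before the first entry containing $U_1$ or $U_2$ onto $\tilde w$. We let the operators standing after the last such entry act on $w$. By Lemma \ref{expansion}, these two ends of the chain are bounded functions. The operators between the two distinguished entries are bounded on $L^2$. Finally, at least $j-r-1$ matrices are undifferentiated and have size $O(\|U\|_\cC)$, so the series converges. This proves \eqref{Hr}.

The other claims follow by Taylor's formula along the segment from $0$ to $U$, since $d_U\cH(s;0)=0$ and $d_U^2\cH(0;0)[V,V]=\|V\|_\cE^2$.
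\end{proof}

\subsection{Linearization and bootstrap argument}

From now on the data are prescribed at $t=1$. By \eqref{sys},
\begin{equation}\label{zeq}
\cD z=\cN:=\sa\dv\cF+i\sfb\,\cG=\cN^2(z,z)+\cN^3,
\end{equation}
where $\cN^3$ comes from the terms $\cT_j$ with $j\ge3$. The classical expansion of $G(h)$ (see \cite{CS,L}) gives
\[
\cN^2(z,z)=-\sa\big(\dv(h\nabla\psi)+\sfb^2(h\,\sfb^2\psi)\big)+\tfrac i2\sfb\big((\sfb^2\psi)^2-|\nabla\psi|^2\big).
\]
Here $h=\sa^{-1}\mathrm{Re}\,z$ and $\nabla\psi=\nabla\sfb^{-1}\mathrm{Im}\,z$. Thus the associated symmetric real-bilinear map is
\begin{equation}\label{N2}
\cN^2(w_1,w_2)=\sum T_m(w_1,w_2),\qquad m\in\cM(\la\jb{\nu}^2).
\end{equation}
Unlabelled sums run over all blocks, and the function $m$ depends only on the signs of the block. We also have
\begin{equation}\label{uz}
\|u\|_{n,p}\lesssim\tn{z}_{n+1,p},\qquad\|\cN_\la\|_{n,p}\lesssim\la\|(\cF,\cG)\|_{n+1,p}.
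\end{equation}
The factor $\la$ in \eqref{N2} and \eqref{uz} is the structure described in the introduction.

Let $\widetilde\Lambda=|D|\Lambda'(|D|)$. The operator $J=e^{-it\Lambda}Se^{it\Lambda}=S-it\widetilde\Lambda$ commutes with $\cD$. From \eqref{zeq},
\begin{equation}\label{JN}
\|P_\la J\cN\|_{n,2}\lesssim\la\big(t\|(\cF,\cG)\|_{n+3,2}+\|S(\cF,\cG)\|_{n+1,2}\big),
\end{equation}
and the same holds for $\cN^3$ with $\sum_{j\ge3}\cT_j$ in place of $(\cF,\cG)$. Define
\[
f=e^{it\Lambda}z,\qquad W=Jz,\qquad X_n(t)=\sup_\la\la^{-1}\big(\|W_\la\|_{n,2}+\|z_\la\|_{n+1,2}\big).
\]
Splitting $\nabla_\xi$ into its radial and angular parts gives $[f_\la]_n\lesssim X_n$. Bernstein's inequality $\|P_\la w\|_{L^2}\lesssim\la\|w\|_{L^1}$ shows that $X_n$ is controlled by Schwartz seminorms of $u$. In particular $X_{9M}(1)\lesssim\e_0$. Our main a priori estimate is the following.

\begin{lem}\label{boot}
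Let $U\in C^\infty([1,T_*];\cS)$ solve \eqref{WW} with the data of Theorem \ref{main}, and set
\[
\mathcal Z(T_*)=\sup_{1\le t\le T_*}\big(t^{-\delta}X_{n_0}(t)+t^{-3}X_{9M}(t)\big).
\]
There are $C_0,\e_*>0$, independent of $T_*$, such that if $\e_0\le\e\le\e_*$ and $\mathcal Z(T_*)\le\e$, then
\[
\mathcal Z(T_*)\le C_0(\e_0+\e^2).
\]
\end{lem}

\section{Estimates for the second approximation}

We begin with the linear flow. The superscripts ``out'' and ``in'' mean that the $L^p$ norms are taken over $|x|\ge t/2$ and $|x|\le t/2$ respectively.

\begin{lem}\label{linear}
Let $\widehat w$ be supported in $\la/2\le|\xi|\le2\la$. For $t\ge1$ and $2\le p\le\infty$,
\begin{align}
\|e^{-it\Lambda}w\|^{\rm out}_{n,\infty}&\lesssim t^{-1}\big(\la^{-1}\|w\|_{n+3,2}\big)^{1/2}[w]_{n+3}^{1/2},\label{out}\\
\|e^{-it\Lambda}w\|^{\rm in}_{n,p}&\lesssim t^{-1}\|e^{-it\Lambda}(xw,\la^{-1}w)\|_{n,p}\lesssim t^{-1}\la^{1-2/p}[w]_n .\label{in}
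\end{align}
Moreover, for every $\mu>0$,
\begin{equation}\label{str}
\|e^{-it\Lambda}w\|_{L^4_{t,x}}\lesssim\jb{\la}^{1/8}\|w\|_{L^2},\qquad\|\jb{\mu x}^{-1}e^{-it\Lambda}w\|_{L^2_{t,x}}\lesssim\mu^{-1/2}\|w\|_{L^2}.
\end{equation}
\end{lem}

\begin{proof}
The flow commutes with $\partial_x$ and $\Omega$, so we may take $n=0$. For \eqref{out}, rotate so that $x=(r,0)$. In polar coordinates put
\[
I(\vartheta,s)=\int_0^\infty e^{i(s\rho-t\Lambda(\rho))}\widehat w(\rho,\vartheta)\,d\rho,\quad\text{so that}\quad e^{-it\Lambda}w(x)=c\int_0^{2\pi}(\partial_sI)(\vartheta,r\cos\vartheta)\,d\vartheta .
\]
We use van der Corput's lemma, the one-dimensional bound $\|\check g\|_{L^1}^2\lesssim\|g\|_{L^2}\|g'\|_{L^2}$ and the Sobolev embedding on the circle. They give
\[
|I|+|\partial_\vartheta I|+\la^{-1}|\partial_sI|\lesssim K:=(t\Lambda''(\la))^{-1/2}\big(\la^{-1}\|w\|_{2,2}\big)^{1/2}[w]_2^{1/2}.
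\]
The set $|\sin\vartheta|\le(r\la)^{-1/2}$ therefore contributes $O((\la/r)^{1/2}K)$. On its complement we write
\[
(\partial_sI)(\vartheta,r\cos\vartheta)=\frac1{r\sin\vartheta}\Big((\partial_\vartheta I)(\vartheta,r\cos\vartheta)-\frac d{d\vartheta}\big[I(\vartheta,r\cos\vartheta)\big]\Big)
\]
and integrate by parts, which gives the same bound. Since $r\ge t/2$ and $\la/\Lambda''(\la)\sim\jb{\la}^{3/2}$, we obtain \eqref{out}.

Now let $|x|\le t/2$. Since $\Lambda'\ge1$, the vector field $V(\xi)=\xi/(t^{-1}x\cdot\xi-|\xi|\Lambda'(|\xi|))$ satisfies $|\partial^\alpha V|\lesssim\la^{-|\alpha|}$ for $|\xi|\sim\la$, uniformly in $(t,x)$. Also $V\cdot\nabla_\xi(x\cdot\xi-t\Lambda)=t$. One integration by parts along $V$ yields
\[
|e^{-it\Lambda}w(x)|\lesssim t^{-1}\int\la^2\jb{\la(x-x')}^{-3}\,|e^{-it\Lambda}(xw,\la^{-1}w)|(x')\,dx',
\]
and \eqref{in} follows.

By Lemma \ref{convex}, the stationary phase estimate \cite[Theorem 2.2]{GNT1} applies. It bounds the kernel of $e^{-it\Lambda}P_\la$ by $C|t|^{-1}(\Lambda'(\la)\Lambda''(\la)/\la)^{-1/2}\sim|t|^{-1}\jb{\la}^{1/2}$. The $TT^*$ argument then gives the first part of \eqref{str}. The second is the local smoothing estimate, proved as in \cite{KPV}. We may assume that $\widehat w$ is supported in a quarter plane centered on the first axis. There $|\partial_1\Lambda|\ge1/\sqrt2$, so we can take $\Lambda$ as a new variable. Plancherel's theorem in $(t,x_2)$ gives $\sup_{x_1}\|e^{-it\Lambda}w\|_{L^2_{t,x_2}}\lesssim\|w\|_{L^2}$. It remains to use $\int\jb{\mu x_1}^{-2}dx_1=\pi/\mu$.
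\end{proof}

The next lemma contains all the information we need about resonances.

\begin{lem}\label{division}
On every block we have $1=A\Phi+B\omega$ and $\Sigma\Phi=A'\Phi+B'\omega$, where
\[
A\in\cM\Big(\frac{\jb{\nu}^2}{\mu\nu^2}\Big),\qquad B\in\cM\Big(\frac{\jb{\nu}^2}{\mu\nu^3}\Big),\qquad A'\in\cM(1),\qquad B'\in\cM\Big(\frac{\jb{\nu}}\nu\Big).
\]
\end{lem}

\begin{proof}
Let $r_j=|\zeta_j|$, and let $\vartheta$ be the angle from $\zeta_1$ to $\zeta_2$. Smooth periodic functions of $\vartheta$ belong to $\cM(1)$. So it suffices to treat separately the sets $|\sin\vartheta|\ge c$ and $|\sin\vartheta|\le2c$, where $c$ is a small constant.

On the first set $1/\omega\in\cM(1/(\mu\nu))$, and we take $A=0$, $B=1/\omega$. If $\mu\ll\nu$ and $\Lambda(r_2),\Lambda(r_3)$ enter $\Phi$ with the same sign, then $|\Phi|\sim\Lambda(\nu)$, and we take $A'=\Sigma\Phi/\Phi$, $B'=0$. In the other cases $\Phi\in\cM(\mu\jb{\nu}^{1/2})$, by the mean value theorem if $\mu\ll\nu$. We then take $A'=0$, $B'=\Sigma\Phi/\omega$.

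On the second set put $\tilde r_3=|r_2\pm r_1|$, with the sign of $\cos\vartheta$. The law of cosines gives
\[
r_3-\tilde r_3=\mp\frac{2\sin\vartheta}{(1+|\cos\vartheta|)(r_3+\tilde r_3)}\,\zeta_1\wedge\zeta_2 .
\]
In particular $\tilde r_3\sim\nu$. Let $\Phi_0$ be $\Phi$ with $r_3$ replaced by $\tilde r_3$. Then
\[
\Phi=\Phi_0+\Xi\omega,\qquad\Xi\in\cM(\jb{\nu}^{1/2}/\nu).
\]
In some locally constant order, $r_1,r_2,\tilde r_3$ are $p,q,p+q$ with $p\sim\mu$ and $q\sim\nu$, and we have $p\in\cM(\mu)$, $q\in\cM(\nu)$. Up to sign, $\Phi_0=\Theta+c_1\Lambda(p)+c_2\Lambda(q)$ with $c_1,c_2\in\{0,2\}$ and
\[
\Theta=\Lambda(p+q)-\Lambda(p)-\Lambda(q)=pq\int_0^1\!\!\int_0^1\Lambda''(sp+s'q)\,ds\,ds'\gtrsim\mu\nu^2\jb{\nu}^{-3/2}.
\]
By Lemma \ref{convex}, each of the positive functions $\Theta,\Lambda(p),\Lambda(q)$ dominates all its own derivatives $(p\partial_p)^i(q\partial_q)^j$. The same is then true of $|\Phi_0|$. Hence $1/\Phi_0\in\cM(\jb{\nu}^{3/2}/(\mu\nu^2))$ and $\Sigma\Phi_0/\Phi_0\in\cM(1)$. Since $\Sigma\omega=2\omega$, we may take
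\[
A=\frac1{\Phi_0},\qquad B=-\frac\Xi{\Phi_0},\qquad A'=\frac{\Sigma\Phi_0}{\Phi_0},\qquad B'=\Sigma\Xi+2\Xi-A'\Xi .\qedhere
\]
\end{proof}

The factor $\omega$ can be exchanged for decay in either space or time.

\begin{lem}\label{null}
Let $m\in\cM(K)$. For $|\alpha|+k\le n$,
\begin{equation}\label{nullx}
\|\jb{\mu x}\partial^\alpha\Omega^kT_{m\omega}(w_1,w_2)\|_{L^2}\lesssim K\mu\nu\|P_{\la_1}w_1\|_{n+1,2}\|P_{\la_2}w_2\|_{n+1,\infty}.
\end{equation}
If $\la_2\le\la_1$, then
\begin{equation}\label{nullt}
t\|T_{m\omega}(z,z)\|_{n,2}\lesssim K\la_1\la_2\|z_{\la_1}\|_{n+1,\infty}[f_{\la_2}]_n ,
\end{equation}
and the symmetric bound holds if $\la_1\le\la_2$.
\end{lem}

\begin{proof}
For \eqref{nullx}, the Leibniz rule reduces us to $n=0$. By \eqref{bil} it then suffices to estimate $xT_{m\omega}$. Absorb the output cutoff in $m$ and use
\[
i\omega x\,e^{ix\cdot\xi}=(\xi_2\Omega_1-\xi_1\Omega_2)e^{ix\cdot\xi}.
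\]
After integration by parts, either $\Omega$ falls on an input and the symbol is $\xi_2m$ or $\xi_1m$, or the symbol is
\[
\xi_2\Omega_1m-\xi_1\Omega_2m=\xi\,\Omega_1m-\xi_1(\Omega_1+\Omega_2)m .
\]
All these symbols belong to $\cM(K\nu)$. For the last one, use the left side if $\mu\in\{\la_1,\la_2\}$, and the right side with $\Omega_1m\in\cM(K\nu/\mu)$ if $\mu=\la$. Now \eqref{bil} gives \eqref{nullx}.

For \eqref{nullt}, express the inputs through $f_{\la_1},f_{\la_2}$, which brings out the factor $e^{it\Phi}$. The field $L=\xi_1\wedge(\nabla_{\xi_1}-\nabla_{\xi_2})$ rotates $\xi_1$ at fixed $\xi$, and $L\Phi=\iota_2\omega\Lambda'(|\xi_2|)/|\xi_2|$. Hence $tm\omega e^{it\Phi}=\tilde mLe^{it\Phi}$ with $\tilde m\in\cM(K\la_2)$. Integrate by parts. When $L$ falls on $\tilde m$, we get a symbol in $\cM(K\la_1)$. When it falls on the first input, that input becomes $\Omega z_{\la_1}$. When it falls on the second, that input becomes $e^{-it\Lambda}xf_{\la_2}$, and the symbol lies in $\cM(K\la_1\la_2)$. In each case \eqref{bil} gives \eqref{nullt}.
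\end{proof}

\begin{lem}\label{gain}
Let $m\in\cM(K)$ and $T\ge1$, and let $I\subset[T,2T]$ be an interval. Then
\[
\Big\|\int_Ie^{it\Lambda}T_m(w_1,w_2)\,dt\Big\|_{n,2}\lesssim K\,\frac{\jb{\nu}}\nu\,(T\mu)^{-1/4}a_1a_2,
\]
where
\begin{align*}
a_1&=\sup_I\big(\|P_{\la_1}w_1\|_{n+1,2}+T\|P_{\la_1}\cD w_1\|_{n,2}\big),\\
a_2&=T\sup_I\big(\|P_{\la_2}w_2\|_{n+1,\infty}+T\|P_{\la_2}\cD w_2\|_{n,\infty}\big).
\end{align*}
\end{lem}

\begin{proof}
By \eqref{bil} the left side is $O(Ka_1a_2)$, which suffices if $T\mu\le1$. Otherwise write $m=mA\Phi+mB\omega$. By \eqref{nf} and \eqref{bil}, the first part contributes $O(K\jb{\nu}^2\nu^{-2}(T\mu)^{-1}a_1a_2)$. By \eqref{nullx} and the dual of the local smoothing estimate in \eqref{str}, the second part contributes at most
\[
C\mu^{-1/2}\,T^{1/2}\,\frac{K\jb{\nu}^2}{\mu\nu^3}\,\mu\nu\,\frac{a_1a_2}T=CK\frac{\jb{\nu}^2}{\nu^2}(T\mu)^{-1/2}a_1a_2 .
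\]
Take the geometric mean of this bound and $Ka_1a_2$.
\end{proof}

Until the end of Section 4 we work under the hypotheses of Lemma \ref{boot}, and $m$ denotes the symbol in \eqref{N2}. We write $I_T=[T,2T]\cap[1,T_*]$ for $1\le T\le T_*$. Interpolation gives $X_{n_0+100}\lesssim\e t^{\delta+300/M}\le\e t^\eta$. Together with \eqref{out}, \eqref{in} and Bernstein's inequality, this yields
\begin{equation}\label{rough1}
\begin{gathered}
\la^{-1}\|(z_\la,W_\la)\|_{n_0+100,2}+[f_\la]_{n_0+100}\lesssim\e t^\eta,\\
\|z_\la\|_{n_0+97,\infty}\lesssim\e t^\eta\min(t^{-1},\la^2).
\end{gathered}
\end{equation}
Summing in $\la$ and using \eqref{uz} and Lemma \ref{expansion}, we obtain
\begin{equation}\label{rough2}
\begin{aligned}
\|u\|_{n_0+95,2}&\lesssim\e t^\eta,&\|u\|_{n_0+95,\infty}+\tn{z}_{n_0+96,\infty}&\lesssim\e t^{-1+2\eta},\\
\|\cN_\la\|_{n_0+90,2}&\lesssim\e^2\la t^{-1+3\eta},\quad&\|\cN_\la\|_{n_0+90,\infty}&\lesssim\e^2\la t^{-2+4\eta}.
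\end{aligned}
\end{equation}
We now remove the losses in $t$, at an order which is still higher than $n_0$. Put
\[
n_1=n_0+70,\qquad\theta(t)=t^{-1}+\e^{-1}\sup_\la\la^{1/4}\|z_\la(t)\|_{n_1,\infty}.
\]
By \eqref{rough1}, $\theta\lesssim t^{-1+\eta}$.

\begin{prop}\label{sharp}
For $t\in I_T$ and $p\in\{4,6\}$,
\begin{gather}
\|f(t)-f(T)\|_{n_0+80,2}\lesssim\e^2T^{-1/5},\label{conv}\\
\tn{z(t)}_{n_1,p}\lesssim\e t^{-1+2/p},\label{Lp}\\
\int_{I_T}\theta(s)\,ds\lesssim1 .\label{theta}
\end{gather}
\end{prop}

\begin{proof}
We have $\partial_tf=e^{it\Lambda}\cN$. By Lemma \ref{expansion} and \eqref{rough2}, $\|\cN^3\|_{n_0+80,2}\lesssim\e^3t^{-2+5\eta}$, which is enough for this part. In $\cN^2$ we may assume by symmetry that $\la_1\le\la_2$. Then $\la_2\sim\nu$ and $\la\la_1\sim\mu\nu$. Apply Lemma \ref{gain} with $n=n_0+80$. By \eqref{rough1} and \eqref{rough2}, $a_1\lesssim\e\la_1T^{3\eta}$ and $a_2\lesssim\e\jb{\nu}^{-9}T^{4\eta}$. The contribution of $\cN^2$ is thus at most
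\[
C\e^2T^{-1/4+7\eta}\sum_{\mu\le\nu}\mu^{3/4}\jb{\nu}^{-6}\lesssim\e^2T^{-1/5}.
\]
This proves \eqref{conv}.

Next, write $f(t)$ as the sum of $f(1)$ and its increments over dyadic time intervals. The piece $g$ belonging to times comparable to $T'$ satisfies
\[
\|g_\la\|_{n_0+80,2}\lesssim\e\,(T')^{-1/5},\qquad\la^{-1}\|g_\la\|_{n_0+80,2}\le[g_\la]_{n_0+80}\lesssim\e\,(T')^\eta .
\]
Both in $\|g_\la\|_{n_1,2}$ and on the right of \eqref{out}, we use the first bound to the power $1/4$ and the second to the power $3/4$. The factor $(T')^{-1/20+3\eta/4}$ is summable, so
\begin{equation}\label{unif}
\|z_\la\|_{n_1,2}\lesssim\e\min(1,\la)^{3/4},\qquad\|z_\la\|_{n_1,\infty}^{\rm out}\lesssim\e\la^{-1/4}t^{-1}.
\end{equation}
For $\la\ge1$ the first estimate comes directly from \eqref{conv}. H\"older's inequality, \eqref{in} and \eqref{rough1} now give
\[
\|z_\la\|_{n_1,p}\lesssim\e\,(\la^{1/4}t)^{-1+2/p}\min(1,\la)^{3/(2p)}+\e t^{-1+\eta}\la^{1-2/p}\jb{\la}^{-30}.
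\]
For $p=4,6$ this is summable in $\la$, and \eqref{Lp} follows.

We turn to \eqref{theta}. By \eqref{rough1}, frequencies outside $[T^{-1/100},T^{1/100}]$ contribute $O(1/T)$ to $\theta$. By \eqref{unif}, so does the region $|x|\ge t/2$. For the remaining part, split $I_T$ into $O(T/\tau)$ intervals of length at most $\tau=T^{1/8}$. On such an interval $I$, with left endpoint $t_0$,
\[
z_\la(t)=e^{-it\Lambda}f_\la(t_0)+\int_{t_0}^te^{-i(t-s)\Lambda}\cN_\la(s)\,ds .
\]
At frequency $\la$ the kernel of $e^{-i(t-s)\Lambda}$ has $L^1$ norm $O((1+\tau\Lambda(\la))^2)$, as one sees from the $H^2$ norm of the rescaled symbol. So, by \eqref{rough2}, the integral term contributes $O(T^{-3/2})$ to $\theta$. For the free term we use \eqref{in}, Bernstein's inequality from $L^4$ to $L^\infty$, and \eqref{str}:
\[
\int_I\la^{1/4}\|e^{-it\Lambda}f_\la(t_0)\|^{\rm in}_{n_1,\infty}\,dt\lesssim\e\,T^{-1+\eta}\tau^{3/4}\la^{3/4}\jb{\la}^{1/8}.
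\]
The sum over $I$ and $\la\le T^{1/100}$ is $O(\e T^{\eta-1/32+1/100})=O(\e)$.
\end{proof}

We can now define the second approximation of $W$. It is $-t\cB(z,z)$, and we denote the remainder by $\tW$:
\[
\cB(w_1,w_2)=\sum T_{mA'}(w_1,w_2),\qquad\tW=W+t\cB(z,z).
\]
We also single out the high-low interactions
\[
\Pi(w)=2\sum_{\la_2\le2^{-10}\la_1}T_m(w,z).
\]

\begin{prop}\label{second}
For $p\in\{4,6\}$,
\begin{equation}\label{B}
\|P_\la\cB(z,z)\|_{n_0+60,p/2}+\|\cN_\la\|_{n_0+60,p/2}\lesssim\e^2\la t^{-2+4/p}.
\end{equation}
Moreover $\cD\tW=\Pi(\tW)+\cR$, where for $n_0\le n\le n_0+20$
\begin{equation}\label{R}
\|\cR_\la\|_{n,2}\lesssim\la\big(\e\theta X_n+\e^2t^{-1}\big).
\end{equation}
\end{prop}

\begin{proof}
For any family of symbols $\tilde m\in\cM(\la\jb{\nu}^2)$, summing \eqref{bil} gives
\begin{equation}\label{family}
\Big\|P_\la\sum T_{\tilde m}(w_1,w_2)\Big\|_{n,p}\lesssim\la\tn{w_1}_{n+2,p_1}\tn{w_2}_{n+2,p_2}.
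\end{equation}
Together with \eqref{Lp}, this proves \eqref{B} for $\cB$. For $\cN$, use \eqref{uz} and Lemma \ref{expansion} instead of \eqref{family}.

Since $Sz^\iota=W^\iota+i\iota t\widetilde\Lambda z^\iota$, the Leibniz rule gives
\[
J\cN^2(z,z)=2\cN^2(W,z)-\sum T_{\Sigma m}(z,z)-it\sum T_{m\Sigma\Phi}(z,z).
\]
Insert $\Sigma\Phi=A'\Phi+B'\omega$ and compute $\cD(t\cB(z,z))$ from \eqref{nf}. The terms containing $tmA'\Phi$ cancel. We find $\cD\tW=\Pi(\tW)+\cR^1+\dots+\cR^5$, with
\begin{align*}
\cR^1&=2\cN^2(W,z)-\Pi(W),&\cR^2&=-it\sum T_{mB'\omega}(z,z),\\
\cR^3&=\sum T_{mA'-\Sigma m}(z,z),&\cR^4&=t\big(\cB(\cN,z)+\cB(z,\cN)-\Pi(\cB(z,z))\big),
\end{align*}
and $\cR^5=J\cN^3$.

In $\cR^1$ the frequency of $W$ is at most a constant times that of $z$. We use \eqref{bil} with $\|W_{\la_1}\|_{n,2}\le\la_1X_n$. In $\cR^2$ we use \eqref{nullt} with $K=\la\jb{\nu}^3/\nu$. In both cases the sum over the frequency of the $L^2$ factor is geometric, and
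\[
\|P_\la(\cR^1+\cR^2)\|_{n,2}\lesssim\la X_n\sum_{\la'}\la'\jb{\la'}^3\|z_{\la'}\|_{n+1,\infty}\lesssim\la\,\e\theta X_n .
\]
By \eqref{family} with $p_1=p_2=4$, the term $\cR^3$ contributes $O(\la\e^2t^{-1})$. By \eqref{B},
\[
\tn{\cN}_{n+2,3}+\tn{\cB(z,z)}_{n+2,3}\lesssim\e^2t^{-4/3}.
\]
So \eqref{family} with exponents $3$ and $6$ shows that $\cR^4$ contributes $O(\la\e^3t^{-1})$.

Finally, from $Sz=W+it\widetilde\Lambda z$ we get $Su=u_1+tu_2$, where $\|u_1\|_{n+4,2}\lesssim\e t^\eta$ and $\|u_2\|_{n+4,6}\lesssim\e t^{-2/3}$. Then \eqref{JN} and Lemma \ref{expansion} give
\begin{align*}
\la^{-1}\|P_\la\cR^5\|_{n,2}&\lesssim t\|u\|_{n+6,6}^2\big(\|u\|_{n+6,6}+\|u_2\|_{n+4,6}\big)+\|u\|_{n+4,\infty}^2\|u_1\|_{n+4,2}\\
&\lesssim\e^3t^{-1}.\qedhere
\end{align*}
\end{proof}

\section{Proof of Lemma \ref{boot}}

We first estimate $X_{n_0}$ by means of the second approximation. We then prove energy estimates of order $N$ and deduce the bound on $X_{9M}$.

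\subsection{Weighted $L^2$ estimates}

By \eqref{rough1}, \eqref{rough2}, \eqref{bil} and Proposition \ref{second},
\[
\|\tW_\la\|_{n_0+20,2}\lesssim\e\la t^\eta,\qquad\|\cD\tW_\la\|_{n_0+10,2}\lesssim\e^2\la t^{-1+3\eta}.
\]
Consider a block of $\Pi(\tW)$ and an interval $I\subset I_T$. On this block $\mu=\la_2$ and $\la\sim\la_1\sim\nu$. We apply Lemma \ref{gain} with $n=n_0$, $a_1\lesssim\e\nu\jb{\nu}^{-10}T^{3\eta}$ and $a_2\lesssim\e T^{4\eta}$. We can also use \eqref{bil} directly, with $\|z_\mu\|_{n_0,\infty}\lesssim\e\mu^2T^\eta$. The two bounds give
\[
\Big\|\int_Ie^{it\Lambda}T_m(\tW,z)\,dt\Big\|_{n_0,2}\lesssim\e^2\la T^{7\eta}\min\big((T\mu)^{-1/4},T\mu^2\big).
\]
Splitting the sum over $\mu$ at $T^{-3/5}$, we get
\[
\Big\|\int_Ie^{it\Lambda}P_\la\Pi(\tW)\,dt\Big\|_{n_0,2}\lesssim\e^2\la T^{-1/10+7\eta},
\]
which is summable over dyadic $T$. Duhamel's formula, \eqref{R} and \eqref{theta} now yield
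\[
\la^{-1}\|\tW_\la(t)\|_{n_0,2}\lesssim\e_0+\e^2+\e^2\int_1^t\big(\theta(s)s^\delta+s^{-1}\big)ds\lesssim\e_0+\e^2t^\delta .
\]
By \eqref{B} with $p=4$, we have $\la^{-1}\|W_\la-\tW_\la\|_{n_0,2}\lesssim\e^2$. Integrating the bound on $\cN$ in \eqref{B} gives $\la^{-1}\|z_\la\|_{n_0+1,2}\lesssim\e_0+\e^2\log t$. Therefore
\begin{equation}\label{low}
X_{n_0}(t)\lesssim\e_0+\e^2t^\delta .
\end{equation}

\subsection{High order Sobolev estimates}

A \emph{word} $\alpha$ is an ordered product of the fields $\partial_t,\partial_1,\partial_2,\Omega,S$ in which $S$ occurs at most once. Let $|\alpha|$ be its length, $e(\alpha)\in\{0,1\}$ the number of letters $S$, and $U_\alpha$ the result of applying it to $U$.

\begin{lem}\label{words}
If $|\alpha|\le N/2+1$, then $\|U_\alpha\|_\cC\lesssim\e t^{e(\alpha)-1+2\delta}$. If in addition $\alpha$ is nonempty and contains neither $\Omega$ nor $S$, then $\|U_\alpha\|_\cC\lesssim\e\theta$. For $|\alpha|\le N$ we have $\|U_\alpha(1)\|_\cE\lesssim\e_0$.
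\end{lem}

\begin{proof}
From $X_{n_0}\le\e t^\delta$, Lemma \ref{linear} and Bernstein's inequality we get $\tn{z}_{n_0-4,\infty}\lesssim\e t^{-1+2\delta}$ and $\tn{W}_{n_0-3,\infty}\lesssim\e t^\delta$. Since $Sz=W+it\widetilde\Lambda z$, it follows that
\begin{equation}\label{decay}
\|S^eu\|_{n_0-10,\infty}\lesssim\e t^{e-1+2\delta},\qquad e=0,1 .
\end{equation}
Put $n_*=n_0-11$. We claim that the following quantities are $O(\e t^{e-1+2\delta})$:
\begin{equation}\label{time}
|S^e\partial_t^jh|_{n,\infty}\ \text{ if }n+\tfrac32j\le n_*,\qquad|S^e\partial_t^j\nabla\psi|_{n,\infty}\ \text{ if }n+\tfrac32(j+1)\le n_* .
\end{equation}
For $j=0$ this follows from \eqref{decay}. Assume the claim up to $j$. Differentiate $(I+RQ)v=v_0$ and invert $I+RQ$ by Lemma \ref{expansion}. This gives the same bound for $|S^e\partial_t^jv|_{n,\infty}$ when $n+\frac32(j+1)\le n_*$. The first formula in \eqref{DN} then gives the claim for $\partial_t^{j+1}h$. By \eqref{sys}, $\partial_t\nabla\psi$ involves at most three derivatives of $h$ and one of $v|_{y=1}$. This gives the claim for $\partial_t^{j+1}\nabla\psi$ and completes the induction. As $\frac34N+100<n_*$, the first assertion follows after commuting the fields. The same induction at $t=1$, starting from the norm $\e_0$ and with one factor in $|\cdot|_{n,2}$, proves the last assertion.

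For the second assertion, write
\[
\partial_x^\beta\partial_t^jz=\partial_x^\beta(-i\Lambda)^jz+\sum_{l<j}\partial_x^\beta(-i\Lambda)^{j-1-l}\partial_t^l\cN,\qquad1\le|\beta|+j\le N/2+1 .
\]
The symbol of the first term is $O(\la)$ at low frequency, so its $\tn{\cdot}_{3,\infty}$ norm is $O(\e\theta)$. By \eqref{time}, \eqref{uz} and Lemma \ref{expansion}, the other terms have norm $O(\e^2t^{-2+4\delta})$. We conclude by \eqref{uz}.
\end{proof}

Let $\cH'(s;U)$ be the $L^2$ gradient of $\cH(s;\cdot)$. It commutes with translations and rotations, and
\[
\cH'(0;U)(e^s\cdot)=\cH'(s;U(e^s\cdot)).
\]
We differentiate these relations. For a nonempty word $\alpha$ and a Schwartz pair $V$, the chain rule gives
\[
\int_{\R^2}\big(\cH'(0;U)\big)_\alpha\cdot V\,dx=\cH^0_2[U_\alpha,V]+F_\alpha[V].
\]
Here $F_\alpha[V]$ is a sum of terms $\cH^e_{r+1}[U_{\alpha_1},\dots,U_{\alpha_r},V]$ with nonempty words $\alpha_i$, of two kinds:
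\begin{itemize}
\item $e=0$, $r\ge2$, and the $\alpha_i$ partition the letters of $\alpha$;
\item $e=e(\alpha)=1$, $r\ge0$, and the $\alpha_i$ partition the letters of $\alpha$ other than $S$.
\end{itemize}
In both cases $|\alpha_i|\le|\alpha|-1$. By Hamilton's equations, $\partial_tU_\alpha$ is pointwise orthogonal to $(\cH'(0;U))_\alpha$. We take $V=\partial_tU_\alpha$ and deduce that the energy
\[
\mathsf E_\alpha=\tfrac12\cH^0_2[U_\alpha,U_\alpha]+F_\alpha[U_\alpha]
\]
satisfies
\begin{equation}\label{energy}
\frac d{dt}\mathsf E_\alpha=\tfrac12\cH^0_3[\partial_tU,U_\alpha,U_\alpha]+(\partial_tF_\alpha)[U_\alpha].
\end{equation}
In $\partial_tF_\alpha$, the letter $\partial_t$ is either added to one of the $\alpha_i$ or forms a new word. Thus all words have length at most $|\alpha|$, and no derivative is lost. For the empty word we let $\mathsf E_\alpha=\cH(U)$, which is conserved.

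Let $\mathcal A_{k,e}$ be the set of words with $|\alpha|\le N$, $e(\alpha)=e$ and at most $k$ letters $\Omega$. Put
\[
E_{k,e}^2=\sum_{\alpha\in\mathcal A_{k,e}}\|U_\alpha\|_\cE^2,\qquad E_{-1,e}=0 .
\]
The first term on the right of \eqref{energy} is $O(\e\theta\|U_\alpha\|_\cE^2)$. To each term of $F_\alpha[U_\alpha]$ and $(\partial_tF_\alpha)[U_\alpha]$ we apply Lemma \ref{ham}, putting $U_\alpha$ and the longest other word in $\cE$. The remaining words, which we call short, have length at most $N/2+1$. So Lemma \ref{words} applies to them.

Suppose first that $e=0$. Each term has at least one short word, so $\sum_{\mathcal A_{k,0}}\mathsf E_\alpha\sim E_{k,0}^2$. If no short word contains $\Omega$, we gain a factor $\e\theta$. Otherwise we gain $\e t^{-1+2\delta}$, and the longest word has at most $k-1$ letters $\Omega$. Hence
\[
\frac d{dt}\sum_{\mathcal A_{k,0}}\mathsf E_\alpha\lesssim\e\theta E_{k,0}^2+\e t^{-1+2\delta}E_{k,0}E_{k-1,0}.
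\]
By \eqref{theta}, $\exp(C\e\int_s^t\theta)\lesssim(t/s)^\delta$ for small $\e$. Gronwall's inequality and induction on $k$ give $E_{k,0}\lesssim\e_0t^{(2k+1)\delta}$. Since $(2N+3)\delta\le\eta$,
\begin{equation}\label{E0}
t^{2\delta}E_{N,0}\lesssim\e_0t^\eta .
\end{equation}

Now let $e=1$. The terms in which $S$ belongs to the longest word are treated as before. In the other terms $S$ belongs to a short word or has been omitted. They are bounded by $Ct^{2\delta}E_{N,0}E_{k,1}\lesssim\e_0t^\eta E_{k,1}$. For a large constant $C$ we therefore have
\[
\widetilde E_k^2:=\sum_{\mathcal A_{k,1}}\mathsf E_\alpha+C\e_0^2t^{2\eta}\sim E_{k,1}^2+\e_0^2t^{2\eta},
\]
and
\[
\frac d{dt}\widetilde E_k\lesssim\e\theta\widetilde E_k+\e t^{-1+2\delta}E_{k-1,1}+\e_0t^\eta .
\]
By induction, $E_{k,1}\lesssim\e_0t^{1+\eta+2k\delta}$. With \eqref{E0}, this proves
\begin{equation}\label{high}
\|z\|_{N,2}\lesssim\e_0t^\eta,\qquad\|Su\|_{N-3,2}\lesssim\e_0t^2 .
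\end{equation}

It remains to estimate $X_{9M}$. Interpolating between \eqref{conv} and \eqref{high}, we get
\[
\|f(t)-f(T)\|_{9M+20,2}\lesssim\e T^{-1/20},\qquad t\in I_T .
\]
Summing over dyadic $T$ and using the Sobolev embedding, we find
\begin{equation}\label{bounded}
\|u\|_{9M+10,2}+\|u\|_{9M+10,\infty}\lesssim\e .
\end{equation}
So Lemma \ref{expansion} applies at order $9M+3$. With \eqref{uz}, \eqref{JN} and \eqref{high}, it gives
\[
\|P_\la J\cN\|_{9M,2}+\|\cN_\la\|_{9M+1,2}\lesssim\e^2\la t^2 .
\]
Integrating $\cD W=J\cN$ and $\cD z=\cN$, we obtain $X_{9M}(t)\lesssim\e_0+\e^2t^3$. Together with \eqref{low}, this proves Lemma \ref{boot}.\qed

\section{Proof of Theorem \ref{main}}

We use the following consequence of the local existence theorem in \cite{ABZ} and the blow-up criterion in \cite{PN}.

\begin{lem}\label{local}
Let $U(1)\in H^\infty(\R^2)$ with $\inf(1+h(1))>0$. Then \eqref{WW} has a unique maximal solution $U\in C([1,T_{\max});H^\infty)$ with positive depth. If $T_{\max}<\infty$, then $\|U(t)\|_{H^{10}}+\|(1+h(t))^{-1}\|_{L^\infty}$ is unbounded on $[1,T_{\max})$.
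\end{lem}

To apply Lemma \ref{boot}, we need to know that spatial decay is preserved.

\begin{lem}\label{schwartz}
If in addition $U(1)\in\cS$, then $U\in C^\infty([1,T_{\max});\cS)$.
\end{lem}

\begin{proof}
Fix $T<T_{\max}$. We consider functions $F$ on $[1,T]\times\R^2$, scalar or with values in $L^2(0,1)$, all of whose $x$-derivatives are bounded in $L^\infty_tL^2_x$. By elliptic regularity, $v$ is such a function. Put $\tau_F(\rho)=\sup_t\|F(t)\|_{L^2(|x|>\rho)}$. For $\kappa>0$, say that $F$ has \emph{type} $\kappa$ if there is $L>1$ such that
\[
\tau_F(L\rho)\le C_{\kappa',k}\big(\tau_U(\rho)^{\kappa'}+\rho^{-k}\big)\qquad\text{for all }0<\kappa'<\kappa,\ k\ge1,\ \rho\ge1 .
\]
Cutting off and interpolating with high Sobolev norms, we get the same bounds for the $L^2$ and $L^\infty$ tails of all $x$-derivatives of $F$. Hence types add under products. They are also preserved by Fourier multipliers whose symbols are smooth with derivatives of polynomial growth. Indeed, for every $k$ such a multiplier is a power of $1-\Delta$ followed by convolution with a kernel of size $O(\jb{x}^{-k-3})$. This applies to $R$, to $\psi\mapsto v_0$, and to the linear flow of \eqref{sys}, since $\Lambda^2$ is a smooth function of $\xi$.

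Now $U$, $Q$ and $v_0$ have type $1$. So does $Qv$, and hence $v$ by \eqref{fix}. It follows that $\cF$ and $\cG$ have type $2$, where for $\cG$ we use the second formula in \eqref{DN}. By Duhamel's formula, $U$ has type $2$. Thus $\tau_U(L\rho)\le C_k(\tau_U(\rho)^{3/2}+\rho^{-k})$. Since $U([1,T])$ is compact in $L^2$, we have $\tau_U(\rho)\to0$ as $\rho\to\infty$. For large $\rho$ we deduce
\[
\tau_U(L\rho)\le L^{-k-1}\tau_U(\rho)+C_k\rho^{-k}.
\]
Iteration gives $\tau_U(\rho)=O(\rho^{-k})$ for every $k$. By interpolation $U\in C([1,T];\cS)$. The equations show that $U\in C^\infty([1,T];H^\infty)$, and interpolation in $(t,x)$ gives the decay of the time derivatives.
\end{proof}

We can now prove the theorem. Let $\e=C_1\e_0$, where $C_1\ge\max(1,4C_0)$ is so large that $\mathcal Z(1)\le\e/2$. Choose $\bar\e$ so small that $\e\le\e_*$ and $C_0\e\le1/4$. By Lemma \ref{schwartz}, $\mathcal Z$ is continuous on $[1,T_{\max})$. By Lemma \ref{boot}, $\mathcal Z\le\e$ implies $\mathcal Z\le\e/2$. Hence $\mathcal Z\le\e$ on the whole interval, and all the estimates of Sections 3 and 4 hold there.

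By \eqref{bounded}, $\|h\|_{L^\infty}\le1/2$ and $(h,\nabla\psi)$ is bounded in $H^{10}$. By \eqref{sys}, $\partial_t\psi$ is then bounded in $L^2$, so $\|\psi\|_{L^2}$ grows at most linearly. Lemma \ref{local} shows that $T_{\max}=\infty$.

The $W^{M,\infty}$ decay is \eqref{decay} with $e=0$, since $2\delta\le\gamma$. The $W^{M,p}$ decay follows by interpolation between \eqref{bounded} and \eqref{Lp}. Finally, \eqref{conv} shows that $f(t)$ converges in $H^M$ to a limit $f_\infty$, with
\[
\|z(t)-e^{-it\Lambda}f_\infty\|_{H^M}\lesssim\e_0^2t^{-1/5}.
\]
Shifting the initial time back to $0$ and setting $z_+=e^{-i\Lambda}f_\infty$ completes the proof of Theorem \ref{main}.\qed

\end{document}
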